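# Exponentially many embedded minimal surfaces of every large genus in the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $g$, the round three-sphere contains at least $1.46^g$ pairwise noncongruent closed embedded minimal surfaces of genus $g$. The best previous bound was quadratic in $g$. The surfaces can be chosen to have no symmetries, and they satisfy Yau's first eigenvalue conjecture. Each consists of three copies of the Clifford torus joined by small Costa–Hoffman–Meeks surfaces, whose genera are prescribed independently.

## 1. Results

Let $n(g)\le\infty$ be the number of closed embedded minimal surfaces of genus $g$ in $\mathbb S^3$, counted modulo $O(4)$. Yau [22, Problem 96] asked for the structure of the space of these surfaces. The known lower bounds, for large $g$, are:

- $n(g)\ge1$, by Lawson [13];
- $n(g)\ge cg/\log\log g$, by Ketover [12];
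- $n(g)\ge\lfloor (g-1)/4\rfloor+1$, by Karpukhin, Kusner, McGrath and Stern [10];
- $n(g)\ge cg^2$, by Kapouleas and McGrath [9].

To our knowledge the last is the best bound to date. An exponential bound was recently proved for a different problem, that of nonorientable surfaces in $\mathbb S^4$ [11].

Yau also conjectured that $\lambda_1=2$ on every closed embedded minimal surface in $\mathbb S^3$ [22, Problem 100]. This is known for particular families, including the Lawson surfaces [1], the doublings in [9], and Wiygul's stacked tori [21, 19].

**Theorem 1.** Let $\Theta=1.4655\ldots$ be the real root of $x^3=x^2+1$. Then
$$\liminf_{g\to\infty} n(g)^{1/g}\ge\Theta .$$
In particular $n(g)\ge1.46^g$ for all large $g$. The same bounds hold if one counts only surfaces whose stabilizer in $O(4)$ is trivial and whose first Laplace eigenspace is spanned by the coordinate functions.

We know of no earlier closed embedded minimal surface in $\mathbb S^3$ proved to have trivial symmetry group.

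Theorem 1 follows from the construction below. A *word* of length $m$ is a sequence $\mathbf k=(k_j)_{j\in\mathbb Z/m}$. The dihedral group of maps $j\mapsto\pm j+j_0$ acts on words.

**Theorem 2.** For every $K$ there is $m_0$ with the following property. To each word $\mathbf k$ of length $m\ge m_0$ with letters in $\{1,\dots,K\}$ one can associate a closed connected embedded minimal surface $M_{\mathbf k}\subset\mathbb S^3$ such that:

(a) $M_{\mathbf k}$ has genus $1+\sum_j(k_j+2)$. Its area tends to $6\pi^2$ as $m\to\infty$.

(b) If two words of length $m$ give congruent surfaces, they lie in the same dihedral orbit. If $\mathbf k$ has trivial dihedral stabilizer, then $M_{\mathbf k}$ has trivial stabilizer in $O(4)$.

(c) $\lambda_1(M_{\mathbf k})=2$, and the first eigenspace is spanned by the coordinate functions.

**Method.** After scaling, the ends of every Costa–Hoffman–Meeks surface have logarithmic growths $(-1,0,1)$, whatever the genus. Used as necks between three sheets, these surfaces therefore exert almost identical forces. So one nondegenerate balanced configuration can be adapted to every word.

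Modelling the sheets on singular solutions of the Jacobi equation is Kapouleas's linearized doubling [7, 8]. Necks along torus knots appear in [20, 12, 9], and Wiygul [21] stacked Clifford tori using catenoids. Hauswirth and Pacard [4] used Costa–Hoffman–Meeks surfaces as gluing pieces in $\mathbb R^3$. The pairing of logarithmically growing Jacobi fields is as in Pérez and Ros [18]. We fix the rotation angles of the necks by a variational Lyapunov–Schmidt argument; compare the variational approach to doublings of Chu and Stern [2]. Apart from standard analysis, the proof uses only facts (N1) and (N2) below.

**Conventions.** $K$ is fixed and $m$ is large. Constants and $o(1)$ terms are uniform in the word. We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le Cm^CY$ with $C=C(K)$. The neck size $\tau$ will be exponentially small in $m$, so $\tilde O(\tau^\epsilon)=o(1)$ for each $\epsilon>0$. We use the orthogonal basis
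$$\mathbf 1=(1,1,1),\qquad \mathbf a=(-1,0,1),\qquad \mathbf b=(1,-2,1).$$

## 2. The necks

Write points of $\mathbb R^3$ as $(x,z)$ with $x\in\mathbb R^2$.

**(N1)** (Costa [3], Hoffman–Meeks [6].) For each $k\ge1$, the Costa–Hoffman–Meeks surface $N=N_k$ is a properly embedded minimal surface of genus $k$, with finite total curvature and three horizontal ends. It is invariant under rotation by $2\pi/(k+1)$ about the $z$-axis. After scaling and translation, its part over $|x|\ge R_0$ consists of three graphs
$$U=(U_1,U_2,U_3)=(\log|x|+\kappa)\,\mathbf a+O(|x|^{-2}),\qquad\kappa=\kappa(k).\tag{2.1}$$

The rotational symmetry excludes terms of order $|x|^{-1}$, and the expansion may be differentiated. We take $R_0\geq 1$ so large that $U_{n+1}-U_n\ge1$. The *core* $N\cap\{|x|\le R_0\}$ is compact and connected, of genus $k$.

**(N2)** (Nayatani [16, 17] for $k\le37$; Morabito [15, Theorem 2] for all $k$.) The space of bounded Jacobi fields on $N_k$ has dimension four.

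Let $\nu$ be the unit normal. Fix a smooth vector field $V$ along $N$ with $V\cdot\nu>0$ and $V=\pm\partial_z$ on each end. For a function $\phi$, let $\vec\phi(x)\in\mathbb R^3$ list the vertical components of $\phi V$ on the three ends. For a vector field $Y$ along a surface transverse to $V$, define the function $Y^V$ by requiring that $Y-Y^VV$ be tangent.

Fix a metric $\gamma$ on $N$ equal to $|x|^{-2}|dx|^2$ on the ends, with area measure $d\mu$. Define
$$J\phi\,d\mu=(V\cdot\nu)\,(\Delta_N+|d\nu|^2)\big((V\cdot\nu)\phi\big)\,dA .$$
The operator $J$ is symmetric with respect to $d\mu$. On each end it has the form $|x|^2\operatorname{div}\big((I+O(|x|^{-2}))\nabla\,\cdot\,\big)$.

Vertical translation, the two horizontal translations, rotation about the $z$-axis, and dilation give solutions $Z=Y^V$ of $JZ=0$. In this order they satisfy
$$\vec Z_0=\mathbf 1,\qquad \vec Z_1,\vec Z_2,\vec Z_3=O(|x|^{-1}),\qquad \vec Z_4=(\log|x|+\kappa-1)\mathbf a+O(|x|^{-1}).\tag{2.2}$$
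The fields $Z_0,\dots,Z_3$ are independent, since $N$ has no continuous symmetry. By (N2) they span the bounded solutions. Choose smooth functions $w_1,w_2,w_3$, supported in the interior of the core, with $\int w_aZ_b\,d\mu=\delta_{ab}$ for $1\le a,b\le3$.

**Lemma 3.** There is a solution $Z_5$ of $JZ_5=0$ with
$$\vec Z_5=(\log|x|+\kappa')\,\mathbf b+O(|x|^{-1}).$$
Moreover $\kappa>0$ and $\kappa-\kappa'>1$.

*Proof.* We differentiate the Hoffman–Meeks deformation of $N$ (see [5]). The notation of this proof is local to it.

Put $q=k+1$ and $\beta=1/q$. For small real $c,\varepsilon$ and for $\lambda>0$, take the curve $w^q=(1-\zeta^2)(\zeta-c)^{q-1}$, punctured over $\zeta=-1,\infty,1$. Set
$$\omega_1=\frac{\lambda w\,d\zeta}{1-\zeta^2},\qquad \omega_2=\frac{(1-\varepsilon\zeta)^2\,d\zeta}{\lambda w(1-\zeta^2)},\qquad x_1+ix_2=\beta\Big(\overline{\int\omega_2}-\int\omega_1\Big),$$
$$z=2\beta\operatorname{Re}\int\frac{1-\varepsilon\zeta}{1-\zeta^2}\,d\zeta=\beta(1+\varepsilon)\log|1+\zeta|-\beta(1-\varepsilon)\log|1-\zeta| .$$
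This is the Weierstrass representation with Gauss map $\lambda w/(1-\varepsilon\zeta)$. For $c=\varepsilon=0$ and the value of $\lambda$ that closes the periods, it is the surface $N_k$ of [6].

*Periods.* The forms $\omega_1,\omega_2$ have no residues, because the deck transformation fixes their poles and multiplies the forms by $e^{\pm2\pi i/q}$. The homology of the compact curve is generated by differences of lifts of $[c,1]$ and of $[-1,c]$. Put
$$I_1=\int_c^1(\zeta-c)^{1-\beta}(1-\zeta^2)^{\beta-1}d\zeta,\qquad I_2=\int_c^1(1-\varepsilon\zeta)^2(\zeta-c)^{\beta-1}(1-\zeta^2)^{-\beta-1}d\zeta .$$
Divergent integrals mean finite parts, that is, analytic continuations in the exponents. With $Q=I_2/I_1$, the period conditions are
$$\lambda^2=Q(c,\varepsilon)=Q(-c,-\varepsilon).\tag{2.3}$$
At $c=\varepsilon=0$, Euler's beta integral gives
$$I_1=\tfrac12B(1-\tfrac\beta2,\beta),\qquad \partial_cI_1=-\tfrac{1-\beta}2B(\tfrac{1-\beta}2,\beta),\qquad I_2=\tfrac12B(\tfrac\beta2,-\beta),$$
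$$\partial_cI_2=\tfrac{1-\beta}2B(\tfrac{\beta-1}2,-\beta)=\tfrac{1+\beta}2B(\tfrac{1+\beta}2,-\beta),\qquad\partial_\varepsilon I_2=-B(\tfrac{1+\beta}2,-\beta).$$
Hence, at this point,
$$\lambda^2=\frac{\Gamma(1-\beta)\,\Gamma(1+\frac\beta2)^2}{\Gamma(1+\beta)\,\Gamma(1-\frac\beta2)^2},\qquad \partial_\varepsilon\log Q=2\Upsilon,\qquad\partial_c\log Q=\frac{1-\beta}\Upsilon-(1+\beta)\Upsilon,$$
where
$$\Upsilon=\frac{\Gamma(\frac{1+\beta}2)\,\Gamma(1-\frac\beta2)}{\Gamma(\frac{1-\beta}2)\,\Gamma(1+\frac\beta2)}>0.$$

The function $\log\Gamma(1-t)-\log\Gamma(1+t)$ is convex on $[0,1)$ and vanishes at $0$. Therefore $\lambda\ge1$.

The product formula for $\Gamma$ gives $-\log\Upsilon=\ell_1-\ell_2+\ell_3-\cdots$, where $\ell_j=\log\frac{j+\beta}{j-\beta}$. The sequence $\ell_j$ is strictly convex and tends to zero, so this sum exceeds $\ell_1/2$. Thus $\Upsilon^{-2}>(1+\beta)/(1-\beta)$, which says that $\partial_c\log Q>0$.

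By the implicit function theorem, (2.3) has an analytic solution with $c(\varepsilon)$ odd, $\lambda(\varepsilon)$ even, and $c'(0)<0$.

*Ends.* As $\zeta\to\pm1$ and as $\zeta\to\infty$, respectively,
$$|x|\sim\frac{(1\mp\varepsilon)^2(1\mp c)^{\beta-1}}{2^{1+\beta}\lambda}\,|1\mp\zeta|^{-\beta},\qquad |x|\sim\lambda|\zeta|^\beta .$$
Up to $O(|x|^{-1})$, the heights of the corresponding ends are therefore
$$\pm\Big((1\mp\varepsilon)\log\frac{2\lambda(1\mp c)^{1-\beta}|x|}{(1\mp\varepsilon)^2}+2\beta\log2\Big),\qquad 2\varepsilon\log\frac{|x|}\lambda .$$
The remainders are real analytic in $(x/|x|^2,\varepsilon)$, because $x/|x|^2$ is a real analytic coordinate at each puncture. Setting $\varepsilon=0$ gives
$$\kappa=\log(2\lambda)+2\beta\log2>\log2.$$
Applying $-\partial_\varepsilon$ at $0$ gives a Jacobi field asymptotic to
$$\mathbf b\log|x|+(f,\ 2\log\lambda,\ f),\qquad f=\log(2\lambda)-2+(1-\beta)c'(0).$$
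Subtracting a multiple of $Z_0$ gives $Z_5$, with
$$\kappa'=\tfrac13(f-2\log\lambda)<\tfrac13(\log2-2).$$
So $\kappa-\kappa'>\frac23(1+\log2)>1$. ∎

**Lemma 4.** If $\phi\in C^2(N)$ is supported in $\{|x|\le R\}$, with $R\ge2R_0$, and $\int\phi w_a\,d\mu=0$ for $a=1,2,3$, then
$$\sup|\phi|\le C(\log R)^2\sup|J\phi|.$$

*Proof.* By conformal invariance, $\Delta_N+|d\nu|^2$ corresponds to a smooth Schrödinger operator on the compactification of $N$. Its Green function, taken modulo the kernel, is bounded by $C(1+|\log\operatorname{dist}|)$. In a conformal coordinate $t$ at a puncture we have $d\mu\le C|t|^{-2}|dt|^2$, and $\phi$ is supported in $|t|\ge c/R$. Hence
$$\phi=\sum_{a=0}^3c_aZ_a+O\big((\log R)^2\sup|J\phi|\big).$$
Evaluating at infinity bounds $c_0$. Pairing with the $w_a$ then bounds $c_1,c_2,c_3$. ∎

## 3. A balanced configuration for every word

Let $T=\mathbb R^2/2\pi\mathbb Z^2$ and $\mathcal L=\Delta+2$. The kernel $\mathcal K$ of $\mathcal L$ consists of the real combinations of $e^{i(\pm x_1\pm x_2)}$. Let $\Pi$ be the orthogonal projection onto $\mathcal K$. Let $G\perp\mathcal K$ solve $\mathcal LG=2\pi(\delta_0-\Pi\delta_0)$. The function $G$ is even.

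Let $G_0=\log r+O(r^2|\log r|)$ be the radial solution of $\mathcal LG_0=2\pi\delta_0$ near $0$. If $v-AG_0(\cdot-p)$ is smooth near $p$ for some constant $A$, we call this difference $v^{\rm reg}$.

Use orthonormal coordinates $x=s\mathbf e+y\mathbf n$, where $\mathbf e=(1,3)/\sqrt{10}$ and $\mathbf n=(3,-1)/\sqrt{10}$. The *knot* $\{y=0\}\subset T$ has length $L=2\pi\sqrt{10}$. Its lifts are the lines $y\in h\mathbb Z$, with $h=2\pi/\sqrt{10}$. In these coordinates the period lattice is generated by $(L,0)$ and $(-3h,h)$.

Let $\sigma$ be the uniform probability measure on the knot, and put $b=2\pi/L$. Since $\sigma$ annihilates $\mathcal K$, the function $P_0=G*\sigma$ solves $\mathcal LP_0=b\sum_j\delta(y-jh)$. Thus
$$P_0=\frac{b\cos\big(\sqrt2(y-h/2)\big)}{2\sqrt2\,\sin(\pi/\sqrt5)}\quad(0\le y\le h),\qquad P_0\ge P_0|_{y=0}=\Lambda_\infty:=\frac{b\cot(\pi/\sqrt5)}{2\sqrt2}>0.\tag{3.1}$$

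Fix a word. Write $\kappa_j,\kappa_j'$ for the constants of $N_{k_j}$, and put $s_j=jL/m$ and $p_j^0=s_j\mathbf e$. Given weights $t_j>0$, distinct points $p_j$, a function $\psi\in\mathcal K$ and a number $\Lambda$, define
$$\Phi=\sum_jt_jG(\cdot-p_j)+m\psi,\qquad\tau=e^{-m\Lambda-G^{\rm reg}(0)},\qquad\tau_j=\tau t_j .$$
Define $E=(E^1,E^2,E^3)$ by
$$E^1_i=\frac1m\Big(\Phi^{\rm reg}(p_i)-t_i(\kappa_i-\log\tau_i)\Big),\qquad E^2_i=\frac{t_i}m\nabla\Phi^{\rm reg}(p_i),\qquad E^3(\zeta)=\frac1m\sum_jt_j\zeta(p_j),$$
where $\zeta\in\mathcal K$. Explicitly,
$$E^1_i=\frac1m\sum_{j\ne i}t_jG(p_i-p_j)+\psi(p_i)-\Lambda t_i-\frac{t_i}m(\kappa_i-\log t_i).\tag{3.2}$$
We regard $E^2$ as a sequence modulo constant sequences. Since $\nabla G$ is odd, $\sum_iE^2_i=mE^3(\nabla\psi)$. So $E=0$ still implies that every $E_i^2$ vanishes.

Write $r_j=\operatorname{dist}(\cdot,p_j)$, $D_j(r)=\{r_j<r\}$, and $\Omega=T\setminus\bigcup_jD_j(\sqrt\tau)$.

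**Proposition 5.** For large $m$ there is a solution of $E=0$ with the following properties.

(i) $t_j=1+o(1)$, $p_j=p_j^0+O(1/m)$, $\psi=o(1)$ and $\Lambda=\Lambda_\infty+o(1)$. Also $\operatorname{dist}(p_i,p_j)=(1+o(1))\operatorname{dist}(p_i^0,p_j^0)$.

(ii) Every variation at this solution with $\Lambda$ fixed and $\sum\dot p_j=0$ satisfies $|\dot t|+|\dot p|+|\dot\psi|\lesssim|\dot E|$.

(iii) $\Phi\ge m\Lambda_\infty/3$ on $\Omega$.

*Proof.* Let $E^\circ$ be $E$ with the last term of (3.2) omitted. By symmetry, $E^\circ$ vanishes at
$$t_j=1,\qquad p=p^0,\qquad\psi=0,\qquad\Lambda=\Lambda_m:=\frac1m\sum_{j\ne0}G(p_j^0).$$
Note that $\Lambda_m\to\Lambda_\infty$.

Write $t=1+A$, $p=p^0+d$ and $\Lambda=\Lambda_m+\lambda$, with $\sum A_j=0$ and $\sum d_j=0$. For sequences put $\|f\|_2^2=\frac1m\sum|f_j|^2$. For $X=(A,d,\psi,\lambda)$ put
$$\|X\|=\|A\|_2+\|m(d_{j+1}-d_j)\|_2+|\psi|+|\lambda| .$$
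This norm controls $\max|d_j|$. On the target use $\|\cdot\|_2$, its quotient norm, and a fixed norm on $\mathcal K^*$. Both spaces have dimension $3m+2$.

Steps 1–3 show that $DE^\circ(0)^{-1}$ is bounded uniformly in $m$.

*Step 1: Fourier decomposition.* The complexified derivative splits into square blocks indexed by the integers $l\in(-m/2,m/2]$. In block $l$,
$$(A_j,d_j)=(A,d)e^{i\xi s_j},\qquad \xi=l/\sqrt{10}.$$
Its norm is comparable to $|A|+|l||d|$. Each of the blocks $l=\pm2,\pm4$ also contains one component of $\psi$ and one of $E^3$. In the other blocks $\psi=0$.

The block $l=0$ is $\lambda\mapsto-\lambda$. For $l\ne0$,
$$\dot E^1=(g_0-\Lambda_m)A-g_1\cdot d+\psi(0),\qquad\dot E^2=g_1A+g_2d+\nabla\psi(0).\tag{3.3}$$
Here, summing over the nonzero $j\in(-m/2,m/2]$,
$$g_0=\frac1m\sum\cos(\xi s_j)G(p_j^0),\quad g_1=-\frac im\sum\sin(\xi s_j)\nabla G(p_j^0),\quad g_2=\frac1m\sum(1-\cos\xi s_j)\nabla^2G(p_j^0).$$

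*Step 2: large $|l|$.* On the knot, for $|s|\le L/2$,
$$G=\log|s|+O(1),\qquad\nabla G=\frac{\mathbf e}s+O(1),\qquad\nabla^2G=\frac{\mathbf n\otimes\mathbf n-\mathbf e\otimes\mathbf e}{s^2}+O\big(1+\big|\log|s|\big|\big).$$
Splitting the sum at $|s|=1/|l|$ and summing by parts gives $g_0=O(\log|l|/|l|)$. The partial sums of $\sum\sin(jt)/j$ are uniformly bounded, so $g_1=O(1)$. Finally,
$$g_2=c_{l,m}(\mathbf n\otimes\mathbf n-\mathbf e\otimes\mathbf e)+O(1),\qquad c_{l,m}=\frac1m\sum\frac{1-\cos\xi s_j}{s_j^2}\ge c|l| .$$
The last inequality follows by keeping the terms with $1\le j\le m/(2|l|)$.

For large $|l|$, (3.3) now gives
$$|A|\le C(|\dot E^1|+|d|),\qquad |l||d|\le C(|\dot E^2|+|A|+|d|).$$
So there is $l_0$, independent of $m$, such that the blocks with $|l|\ge l_0$ have uniformly bounded inverses.

*Step 3: fixed $l\ne0$.* The block converges as $m\to\infty$. It suffices to show that the limit is injective.

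Let $P_l=G*(e^{i\xi s}\sigma)$. Let braces denote the mean of the limits at the origin from $y>0$ and from $y<0$. Then
$$g_0\to P_l(0),\qquad g_1\to\{\nabla P_l\},\qquad g_2\to\{\nabla^2(P_0-P_l)\}.$$
To check the last two limits, average the convolution integrals over $\pm y$. Since $G$ is even, the factors $e^{-i\xi s}$ and $1-e^{-i\xi s}$ may then be replaced by $-i\sin\xi s$ and $1-\cos\xi s$. The integrands become uniformly bounded, and dominated convergence applies.

Let $(A,d,\psi)$ be in the kernel of the limit block, with $d=d_s\mathbf e+d_y\mathbf n$. Put
$$W=AP_l-d\cdot\nabla P_l+\psi=e^{i\xi s}f(y).$$
Periodicity gives $f(y+h)=e^{i\vartheta}f(y)$, where $\vartheta=3\pi l/5$.

The equation $\dot E^3=0$ says that $(A-d\cdot\nabla)(e^{i\xi s}\sigma)$ annihilates $\mathcal K$. Hence $\mathcal LW$ is $2\pi$ times this distribution. Thus $f''=\omega^2f$ on $(0,h)$, with $\omega^2=\xi^2-2$, and the jumps at $0$ are
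$$[f]=-bd_y,\qquad[f']=b(A-i\xi d_s).$$
Since $\{\nabla^2P_0\}=-2\Lambda_\infty\mathbf n\otimes\mathbf n$, the equations (3.3) become
$$\{f\}=\Lambda_\infty A,\qquad i\xi\{f\}=0,\qquad\{f'\}=2\Lambda_\infty d_y .$$
So $A=0$, $f(0+)=-bd_y/2$ and $f(h-)=e^{i\vartheta}bd_y/2$.

Put $u=\omega h=\frac\pi5\sqrt{l^2-20}$. Then $\sinh u\ne0$, and
$$f(y)=\frac{bd_y}2\,\frac{e^{i\vartheta}\sinh\omega y-\sinh\omega(h-y)}{\sinh u},\qquad\{f'\}=\frac{b\omega d_y}2\,\frac{\cosh u+\cos\vartheta}{\sinh u}.$$
It follows that $Q_ld_y=0$, where
$$Q_l=\cosh u+\cos\frac{3\pi l}5-c_*\frac{\sinh u}u,\qquad c_*=\frac{2\pi}{\sqrt5}\cot\frac\pi{\sqrt5}=0.470\ldots<\frac12 .$$
This number never vanishes:

- If $|l|=1$ or $2$, then $u=iv$ with $\pi/2<v<\pi$, and all three terms are negative.
- If $|l|=3$, then $u=iv$ with $2<v<2\pi/3$, so $Q_l>-\frac12+\frac45-\frac14>0$.
- If $|l|=4$, then $Q_l>2\cos\frac{2\pi}5-\frac12>0$.
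- If $|l|\ge5$, then $u\ge\pi/\sqrt5$ and $\cosh u>2$, so $Q_l>\frac12\cosh u-1>0$.

Hence $d_y=0$ and $f=0$. The jump of $f'$ gives $d_s=0$, and then $\psi=W=0$.

*Step 4: the nonlinear equation.* For $0<|j|\le m/2$, write $d_i-d_{i-j}=\frac{|j|}my_i^j$. Then $\|y^j\|_2\le\|X\|$. On a ball $\|X\|\le cm^{-1/2}$ with $c$ small, all $A_i$ and $y_i^j$ are small.

Consider the interaction of $p_i$ with $p_{i-j}$ in $E^\circ$ as a function of $(A_i,A_{i-j},y_i^j)$. Its $C^2$ norm is at most $C/|j|$. The remaining terms are uniformly smooth in $(A_i,d_i,\psi,\lambda)$. Using $\|f_1f_2\|_2\le m^{1/2}\|f_1\|_2\|f_2\|_2$ and summing over $j$, we get
$$\|D^2E^\circ\|\le Cm^{1/2}\log m$$
on this ball. Also, $E-E^\circ$ and its derivative are $O(1/m)$.

The contraction principle now gives a zero of $E$ with $\|X\|\le C/m$, at which $DE^{-1}$ is uniformly bounded. In particular $|A_j|\le Cm^{-1/2}$ and $|d_{j+1}-d_j|\le Cm^{-3/2}$. This proves (i).

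*Step 5: (ii) and (iii).* The substitution $(t,\psi,\Lambda)\mapsto(ct,c\psi,\Lambda+\frac1m\log c)$ preserves the equation $E=0$. So $(t,0,\psi,1/m)$ is annihilated by $DE$. Given a variation as in (ii), subtract this vector multiplied by the mean of $\dot t$. The result satisfies the constraint $\sum A_j=0$, and its $\lambda$-component is $-1/m$ times that mean. The bound on $DE^{-1}$ gives (ii).

For (iii), let $p_j$ be nearest to $x\in\Omega$. Then $\operatorname{dist}(x,p_i)\ge c|i-j|/m$, where $|i-j|$ is cyclic distance. So the points $p_i\neq p_j$ within distance $\epsilon$ of $x$ contribute $O(\epsilon|\log\epsilon|)$ to $\Phi(x)/m$. Since $\frac1m\sum t_i\delta_{p_i}\to\sigma$ weakly, we obtain, uniformly in $x$,
$$\Phi(x)=t_jG(x-p_j)+m\big(P_0(x)+o(1)\big).$$
As $r_j\ge\sqrt\tau$, the first term is at least $-(\frac12+o(1))m\Lambda_\infty$. Now use (3.1). ∎

Fix this solution. The discs $D_j(4/m)$ are disjoint, and
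$$\mathcal L\Phi=2\pi\sum t_j\delta_{p_j},\qquad\nabla\Phi^{\rm reg}(p_j)=0,\tag{3.4}$$
$$\Phi=t_j\big(\log(r_j/\tau_j)+\kappa_j\big)+\tilde O(r_j^2)\qquad(\tau/2\le r_j\le4/m).\tag{3.5}$$
The expansion (3.5) may be differentiated.

## 4. The gluing problem

From now on the sphere has radius $\sqrt2$. In the coordinates
$$(x,z)\mapsto\sqrt2\Big(\cos\big(\tfrac\pi4-\tfrac z{\sqrt2}\big)e^{ix_1},\ \sin\big(\tfrac\pi4-\tfrac z{\sqrt2}\big)e^{ix_2}\Big),\qquad x\in T,$$
its metric is $(1+\sin\sqrt2z)\,dx_1^2+(1-\sin\sqrt2z)\,dx_2^2+dz^2$. Horizontal translations are isometries. The graph of a function $u$ has area density
$$F(u,\nabla u)=\Big(\cos^2(\sqrt2u)+|\nabla u|^2-(u_{x_1}^2-u_{x_2}^2)\sin(\sqrt2u)\Big)^{1/2}.$$
Let $\mathcal E(u)=\operatorname{div}F_{\nabla u}-F_u$, and let $\mathcal E_0$ be the Euclidean minimal graph operator. Since $F$ is even in $\nabla u$,
$$\begin{aligned}\mathcal E(u)&=\mathcal E_0(u)+2u+u\star\nabla^2u+\nabla u\star\nabla u+u\star u\star u,\\ \mathcal E_0(u)&=\Delta u+\nabla u\star\nabla u\star\nabla^2u .\end{aligned}\tag{4.1}$$
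Here $\star$ denotes multilinear expressions with coefficients smooth in $(u,\nabla u)$.

**Initial surfaces.** Let $\theta\in(\mathbb R/2\pi\mathbb Z)^m$. Define a surface $M_\theta$ as follows.

- Over $D_j(2\sqrt\tau)$, take $N_{k_j}$, rotated by $\theta_j$, scaled by $\tau_j$ and centred at $(p_j,0)$.
- Outside the discs $D_j(3\sqrt\tau)$, take the three graphs $\tau\Phi\,\mathbf a$.
- In between, interpolate the graph functions with a radial cutoff.

By (2.1) and (3.5), the two triples of functions differ by $\tilde O(\tau^2)$ where $r_j$ is comparable to $\sqrt\tau$. The same holds for their scale-invariant derivatives.

Thus $M_\theta$ consists of $m$ cores and three *sheets* $u=(u_1,u_2,u_3)$. By Proposition 5(iii) and the choice of $R_0$, consecutive sheets are at least $\tau/2$ apart. So $M_\theta$ is embedded. It is connected, and
$$\chi(M_\theta)=-3m+\sum_j(-1-2k_j)=-2\sum_j(k_j+2).\tag{4.2}$$

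Let $\rho$ equal $r_j$ on $D_j(1/m)$ and $2/m$ outside the discs $D_j(2/m)$, interpolated with a fixed radial profile. Transplant $V$, $\gamma$ and $w_a$ from the models to the necks, rotating $V$ but not rescaling it. Call the transplanted functions $w_{ja}$. Extend $V$ and $\gamma$ to the sheets by $V=\pm\partial_z$ and $\gamma=\rho^{-2}|dx|^2$. The notations $\vec\phi$, $Y^V$ and $d\mu$ extend accordingly.

The surfaces $(M_\theta,\gamma)$ have uniformly bounded local geometry and area $\tilde O(1)$. Hölder and $C^n$ norms on them are taken with respect to $\gamma$. All estimates will be uniform in $\theta$.

Fix a smooth function $\chi_0\ge0$ on $T$, not identically zero, supported away from the knot. Let $\mathcal W$ be the space of functions
$$w=\sum_{j,a}\mu_{ja}w_{ja}+w^0,$$
where $w^0$ is supported on the sheets and $\vec w^{\,0}=\rho^2\chi_0\zeta_w\mathbf 1$ for some $\zeta_w\in\mathcal K$. Put $|w|=\max|\mu_{ja}|+|\zeta_w|$.

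**Perturbations.** Let $\chi_j$ be a radial cutoff equal to $1$ on $D_j(2/m)$ and supported in $D_j(3/m)$; here we index the necks by $j=1,\dots,m$. For $d\in(\mathbb R^2)^m$ put
$$Y_d=\sum_{j=1}^m\chi_jd_j,\qquad\Psi_d(x,z)=(x+\tau^{-1}Y_d(x),z),\qquad X_{\phi,d}=\Psi_d\circ(\mathrm{id}_{M_\theta}+\phi V).$$
Define $\mathcal H=\mathcal H(\phi,d)$ by the first variation formula for $X_{\phi,d}$:
$$\delta_Y\mathrm{Area}=-\int\mathcal H\,Y^Vd\mu .\tag{4.3}$$
The immersion is minimal exactly when $\mathcal H=0$. On the sheets,
$$\vec{\mathcal H}_n=\rho^2\det(D\Psi_d)\,\Big[\mathcal E\big((u_n+\vec\phi_n)\circ\Psi_d^{-1}\big)\Big]\circ\Psi_d .\tag{4.4}$$
The function $\mathcal H$ depends on $d$ only over the annuli $2/m\le r_j\le3/m$.

**Forces.** Let $S(u)=F\,I-\nabla u\otimes F_{\nabla u}$, and let $\hat r$ be the outward unit radial vector. Define
$$\mathcal F_j(\phi)=\sum_{n=1}^3\int_{r_j=1/m}S(u_n+\vec\phi_n)\,\hat r\ \in\mathbb R^2 .$$
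Let $e$ be a constant horizontal vector, and let $\chi$ be a cutoff equal to $1$ near the $j$th core and supported in $D_j(1/m)$. The first variation of area under $\chi e$ is $\sum_n\int e\cdot S\nabla\chi$. Letting $\chi$ tend to the indicator of the disc gives
$$\mathcal F_j\cdot e=\int_{M_\theta\cap\{r_j\le1/m\}}\mathcal H\,e^Vd\mu .\tag{4.5}$$

Up to cubic terms, $S(u)=I+\frac12S_2(u,u)$, where
$$S_2(u,v)=(\nabla u\cdot\nabla v-2uv)I-\nabla u\otimes\nabla v-\nabla v\otimes\nabla u .$$
One has $\operatorname{div}S_2(u,v)=-(\mathcal Lu)\nabla v-(\mathcal Lv)\nabla u$. Suppose $v=AG_0(\cdot-p_j)+v^{\rm reg}$ on $D_j(2/m)$, with $v^{\rm reg}$ smooth. Apply the divergence theorem on an annulus whose inner radius tends to zero. By (3.4),
$$\int_{r_j=1/m}S_2(\Phi,v)\hat r=-2\pi t_j\nabla v^{\rm reg}(p_j)-\int_{D_j(1/m)}(\mathcal Lv^{\rm reg})\nabla\Phi .\tag{4.6}$$

**The equation.** The unknown is $\Xi=(\phi,d,w)$, where
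$$\phi\in C^{2,1/2}(M_\theta),\qquad\phi\perp\mathcal W\ \text{ in }L^2(d\mu),\qquad\sum d_j=0,\qquad w\in\mathcal W .$$
Put $\|\Xi\|=\|\phi\|_{C^{2,1/2}}+\max|d_j|+|w|$. We shall solve $\mathcal P(\Xi)=0$, where
$$\mathcal P(\Xi)=\Big(\mathcal H(\phi,d)-w,\ \big(\tau^{-1}\mathcal F_j(\phi)\big)_j\Big)\in C^{0,1/2}(M_\theta)\times\big((\mathbb R^2)^m/\text{constants}\big).$$

**Lemma 6.** We have $\|\mathcal P(0)\|\lesssim\tau^2$, and $\|D^2\mathcal P\|\lesssim\tau^{-1}$ on the ball $\|\Xi\|\le\tau^{3/2}$. The derivatives $\mathcal H'$ and $\mathcal F_j'$ at $0$, in a direction $\Xi$, satisfy
$$\mathcal H'=J\phi+\tilde O(\tau\|\Xi\|)\quad\text{over }D_j(2\sqrt\tau),\tag{4.7}$$
$$\vec{\mathcal H}'=\rho^2\mathcal L\big(\vec\phi-(Y_d\cdot\nabla\Phi)\mathbf a\big)+\tilde O\big((\tau+\tau^2\rho^{-2})\|\Xi\|\big)\quad\text{on the sheets},\tag{4.8}$$
$$\tau^{-1}\mathcal F_j'=\int_{r_j=1/m}S_2(\Phi,\mathbf a\cdot\vec\phi)\hat r+\tilde O(\tau\|\Xi\|).\tag{4.9}$$

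*Proof.* Near a core, dilation by $\tau_j^{-1}$ makes the ambient metric smoothly $O(\tau)$-close to the Euclidean one. There $\mathcal H(\phi)=\tau_j\hat{\mathcal H}(\phi/\tau_j)$, where $\hat{\mathcal H}$ is $O(\tau)$-close to the corresponding operator of $N_{k_j}$. This gives all the claims on the cores.

On the sheets, $|\nabla u|\le C$ and $\rho^n|\nabla^nu|\lesssim\tau$ for each fixed $n\ge0$. By (4.1),
$$\rho^2\mathcal E(u_n)=\rho^2\mathcal E_0(u_n)+\tilde O(\tau^2+\tau\rho^2),\qquad \rho^2\mathcal E(u_n)=\rho^2\mathcal Lu_n+\tilde O(\tau^2+\tau^3\rho^{-2}),$$
also in Hölder norms. Where $r_j\le2\sqrt\tau$, use the first formula and $\mathcal E_0(u_n)=0$. Elsewhere use the second, with $\rho^2\mathcal Lu_n=\tilde O(\tau^2)$. This gives $\|\mathcal H(0)\|\lesssim\tau^2$.

Linearizing (4.1) gives (4.7) and the $\phi$-part of (4.8). By (4.4), the derivative in $d$ is
$$\tau^{-1}\rho^2\big[\operatorname{div}(\mathcal E(u_n)Y_d)-D\mathcal E(u_n)(Y_d\cdot\nabla u_n)\big].$$
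It is supported in the annuli $2/m\le r_j\le3/m$, as is $\mathcal L(Y_d\cdot\nabla\Phi)$ on the sheets. On these annuli $u=\tau\Phi\mathbf a$ and $\mathcal E(u_n)=\tilde O(\tau^2)$. This completes (4.8).

Dilating a sheet by $\rho^{-1}$ near a given point shows that the second derivative in $\phi$ is $O(\rho^{-1})=O(\tau^{-1})$. On the annuli, (4.4) is a smooth function of the 2-jets of $u+\vec\phi=\tilde O(\tau)$ and of $\tau^{-1}Y_d$. It vanishes when the first jet vanishes. Hence the second derivatives involving $d$ are also $\tilde O(\tau^{-1})$.

The claims about $\mathcal F_j$ follow from the Taylor expansion of $S$. The quadratic term of $\mathcal F_j(0)$ vanishes by (4.6) with $v=\Phi$, so $\mathcal F_j(0)=\tilde O(\tau^3)$. ∎

## 5. The linear estimate

**Proposition 7.** $D\mathcal P(0)$ is invertible, and $\|D\mathcal P(0)^{-1}\|\lesssim1$.

*Proof.* The derivative of $\mathcal H$ in $\phi$ is a scalar elliptic operator on a closed surface. The finite-dimensional unknowns and conditions are equal in number. So $D\mathcal P(0)$ is Fredholm of index zero. Put
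$$\eta=\|D\mathcal P(0)\Xi\|+\tau^{1/4}\|\Xi\| .$$
It suffices to prove $\|\Xi\|\lesssim\eta$, since the last term can then be absorbed.

*Step 1: the overlap.* On the cylinders $\tau^{3/4}\le r_j\le\tau^{1/4}$, (4.8) gives $\Delta_\gamma\vec\phi=\tilde O(\eta)$. Subtract the solution with the same right side and zero boundary values. That solution is $\tilde O(\eta)$, by a barrier quadratic in $\log r_j$. The remainder is harmonic, and its nonconstant Fourier modes are $O(\tau^{1/4}\|\Xi\|)$ near the middle of the cylinder. So there are $\alpha_j,\beta_j\in\mathbb R^3$, of size $\tilde O(\|\Xi\|)$, with
$$\vec\phi=\alpha_j\log(r_j/\tau_j)+\beta_j+\tilde O(\eta)\quad\text{in }C^1\text{ on }\sqrt\tau\le r_j\le2\sqrt\tau .\tag{5.1}$$

*Step 2: conditions imposed by the necks.* Let $Z$ be a Jacobi field on $N_{k_j}$ with $\vec Z=\alpha\log|x|+\beta+O(|x|^{-1})$. Green's formula over $D_j(\sqrt\tau)$, together with (4.7) and (5.1), gives
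$$\sum_a\mu_{ja}\int w_aZ\,d\mu=2\pi(\alpha_j\cdot\beta-\beta_j\cdot\alpha)+\tilde O(\eta).$$
Taking $Z=Z_1,Z_2,Z_3$ shows that $|\mu_{ja}|\lesssim\eta$. Taking $Z=Z_0,Z_4,Z_5$ then shows that
$$\mathbf 1\cdot\alpha_j=\tilde O(\eta),\qquad\mathbf a\cdot\beta_j=(\kappa_j-1)\,\mathbf a\cdot\alpha_j+\tilde O(\eta),\qquad\mathbf b\cdot\beta_j=\kappa_j'\,\mathbf b\cdot\alpha_j+\tilde O(\eta).\tag{5.2}$$

*Step 3: passage to the torus.* Let $G_1=1+O(r^2)$ be the smooth radial solution of $\mathcal LG_1=0$. Inside $D_j(\sqrt\tau)$, replace $\vec\phi$ by $\alpha_jG_0+(\beta_j-\alpha_j\log\tau_j)G_1$, centred at $p_j$. Interpolate on the annulus in (5.1). By (4.8) and (3.4), the resulting function $\mathbf v$ satisfies, as a distribution on $T$,
$$\mathcal L\big(\mathbf v-(Y_d\cdot\nabla\Phi)\mathbf a\big)=2\pi\sum_j\big(\alpha_j\delta_{p_j}-\mathbf a\,t_jd_j\cdot\nabla\delta_{p_j}\big)+\chi_0\zeta_w\mathbf 1+\mathbf f .\tag{5.3}$$
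Here $\mathbf f$ is supported in $\Omega$ and $|\mathbf f|\lesssim\eta\rho^{-2}$.

We have $\int_\Omega\rho^{-2}\lesssim1$, and $G$ has a logarithmic singularity. Hence $|G*\mathbf f|\lesssim\eta$ on $T$ and $\rho|\nabla G*\mathbf f|\lesssim\eta$ on $\Omega$. Replace $\mathbf v$ by $\mathbf v-\frac1{2\pi}G*\mathbf f$. Then (5.3) holds with $\mathbf f$ replaced by $\Pi\mathbf f=\tilde O(\eta)$. Moreover,
$$\mathbf v=\vec\phi+\tilde O(\eta)\ \text{ in }C^1(\Omega),\qquad\mathbf v^{\rm reg}(p_j)=\beta_j-\alpha_j\log\tau_j+\tilde O(\eta),\tag{5.4}$$
and $\mathcal L\mathbf v^{\rm reg}=\Pi\mathbf f$ on $D_j(2/m)$. We estimate the three components of $\mathbf v$ separately.

*Step 4: the component $v=\mathbf 1\cdot\mathbf v$.* Pair this component of (5.3) with $\zeta_w$ and use (5.2). This gives $|\zeta_w|\lesssim\eta$. Convolving with $G$ then gives $v=\zeta+\tilde O(\eta)$ on $\Omega$, for some $\zeta\in\mathcal K$. Since $\phi\perp\mathcal W$, we have $\int\chi_0\zeta\,(\mathbf 1\cdot\vec\phi)\,dx=0$. Thus $|\zeta|\lesssim\eta$, and $|v|\lesssim\eta$ on $\Omega$.

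*Step 5: the component $v=\mathbf b\cdot\mathbf v$.* On the circle $r_j=\sqrt\tau$ define
$$Bv=v-\big(\log(r_j/\tau_j)+\kappa_j'\big)\,r_j\partial_{r_j}v .$$
The coefficient in parentheses is positive. By (5.1)–(5.4), $|\mathcal Lv|\lesssim\eta$ in $\Omega$ and $|Bv|\lesssim\eta$ on $\partial\Omega$.

The function $\bar\Phi=\Phi-\frac12$ is positive on $\Omega$ and satisfies $\mathcal L\bar\Phi=-1$. By (3.5) and Lemma 3,
$$B\bar\Phi=t_j(\kappa_j-\kappa_j')-\tfrac12+o(1)\ge\tfrac12 .$$
Let $c=\max_\Omega|v|/\bar\Phi$. Changing the sign of $v$ if necessary, $c\bar\Phi-v$ is nonnegative and vanishes somewhere.

At an interior zero, $\mathcal L(c\bar\Phi-v)\ge0$, so $c\le|\mathcal Lv|$. At a boundary zero, $B(c\bar\Phi-v)\le0$, so $c\le2|Bv|$. In either case $|v|\lesssim\eta$ on $\Omega$.

*Step 6: the component $v=\frac12\mathbf a\cdot\mathbf v$.* Put $A_j=\frac12\mathbf a\cdot\alpha_j$. By (5.3), for some $\dot\psi\in\mathcal K$,
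$$v=Y_d\cdot\nabla\Phi+\sum_j\big(A_jG-t_jd_j\cdot\nabla G\big)(\cdot-p_j)+m\dot\psi .\tag{5.5}$$
Consider the variation $(\dot t,\dot p,\dot\psi)=(A,d,\dot\psi)$ of the configuration, with $\Lambda$ fixed. Near $p_i$ we have $Y_d=d_i$. So (5.5) says that $v(p_i+x)$ is the derivative of $\Phi(p_i+x)$ under this variation. Consequently
$$m\dot E^1_i=v^{\rm reg}(p_i)-A_i(\kappa_i-1-\log\tau_i),\qquad m\dot E^2_i=t_i\nabla v^{\rm reg}(p_i).$$

The first expression is $\tilde O(\eta)$, by (5.2) and (5.4). By (4.6) and (4.9),
$$\tau^{-1}\mathcal F_i'=-4\pi t_i\nabla v^{\rm reg}(p_i)+\tilde O(\eta),$$
so $\dot E^2=\tilde O(\eta)$ modulo constants. Pairing the $\mathbf a$-component of (5.3) with $\mathcal K$ gives $\dot E^3=\tilde O(\eta)$.

Proposition 5(ii) now yields $|A|+|d|+|\dot\psi|\lesssim\eta$. By (5.5), $|v|\lesssim\eta$ on $\Omega$.

*Step 7: conclusion.* We have shown that $|d|+|w|\lesssim\eta$, and that $|\vec\phi|\lesssim\eta$ on $\Omega$. By (5.1), $|\alpha_j|+|\beta_j|\lesssim\eta$. So $\phi$ is $\tilde O(\eta)$ in $C^1$ on the annulus in (5.1).

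Cut $\phi$ off on this annulus, and apply (4.7) and Lemma 4 on each neck. This gives $\sup|\phi|\lesssim\eta$. Local Schauder estimates on $(M_\theta,\gamma)$ give $\|\Xi\|\lesssim\eta$. ∎

## 6. Existence: proof of Theorem 2(a)

By Lemma 6 and Proposition 7, the map $\Xi\mapsto\Xi-D\mathcal P(0)^{-1}\mathcal P(\Xi)$ is a contraction of the ball of radius $\tau^{3/2}$. So for each $\theta$ this ball contains a unique solution $\Xi(\theta)=(\phi,d,w)$. It satisfies
$$\|\Xi(\theta)\|\lesssim\tau^2,\qquad\mathcal H=w,\qquad\mathcal F_1=\dots=\mathcal F_m .$$
Elliptic regularity makes $\phi$ smooth.

The immersion $X_{\phi,d}$ is an embedding. Indeed, the rescaled cores move by $\tilde O(\tau)$ in $C^1$, the sheets move by much less than their separation, and $\Psi_d$ is a diffeomorphism.

For nearby values of $\theta$, identify the surfaces $M_\theta$ by diffeomorphisms that rotate the cores and are the identity outside the discs $D_j(1/(2m))$. Then $\mathcal W$ and the condition $\phi\perp\mathcal W$ do not depend on $\theta$. By the implicit function theorem and uniqueness, $\Xi(\theta)$ is smooth in $\theta$. So the area of $X_{\phi,d}$ is a smooth function on the compact torus $(\mathbb R/2\pi\mathbb Z)^m$.

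**Choose $\theta$ to minimize this function.** We claim that then $w=0$.

*Rotation of a neck.* Differentiate the area in $\theta_j$, using (4.3). Only the velocity on the support of $w$ matters. There it is the sum of three terms:

- $\dot\phi V$, which contributes zero because $\dot\phi\perp\mathcal W$;
- the translation $\dot d_i/\tau$ of each core, which contributes $-\tau^{-1}\sum_i\mathcal F_i\cdot\dot d_i=0$, by (4.5) and $\sum\dot d_i=0$;
- the rotation field $Y$ of the $j$th core, for which $Y^V=\tau_j(Z_3+\tilde O(\tau))$.

Since the derivative vanishes, $|\mu_{j3}|\lesssim\tau|w|$.

*Horizontal translations.* Apply (4.3) to a constant horizontal field $e$, which is a Killing field. Over the support of $\chi_0$ we have $e^V=\tilde O(\tau)$. So (4.5) gives $|\sum_j\mathcal F_j|\lesssim\tau|w|$. The forces are all equal, so each obeys this bound.

By (4.5) again, $\mathcal F_j$ is the vector $(\mu_{j1},\mu_{j2})$ rotated by $\theta_j$, up to $\tilde O(\tau|w|)$. Hence $|\mu_{j1}|+|\mu_{j2}|\lesssim\tau|w|$.

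*The other Killing fields.* Each $\zeta\in\mathcal K$ is the normal component along $\{z=0\}$ of a Killing field $Y$ of the sphere. These are the infinitesimal rotations that mix the two factors of $\mathbb C^2$. For $|\zeta|=1$, the triple associated with $Y^V$ is $\zeta\mathbf 1+\tilde O(\tau)$ over the support of $\chi_0$, and $Y^V=O(1)$ on the cores. So (4.3) gives
$$\Big|\int\chi_0\zeta_w\zeta\Big|\lesssim\max|\mu_{ja}|+\tau|w|\lesssim\tau|w|.$$

Together these estimates give $|w|\lesssim\tau|w|$. Hence $w=0$ for large $m$, and $X_{\phi,d}$ is minimal. Call its image $M_{\mathbf k}$.

Its genus is $1+\sum(k_j+2)$, by (4.2). Its area tends to $3|T|=12\pi^2$, which becomes $6\pi^2$ in the unit sphere. ∎

## 7. Congruences: proof of Theorem 2(b)

The $j$th core $C_j$ of $M_{\mathbf k}$ has genus $k_j\ge1$ and lies within $\tilde O(\tau)$ of $(p_j,0)$. By Proposition 5(i), consecutive cores are at distance $(1+o(1))L/m$. All other pairs are at distance at least $(2-o(1))L/m$.

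Let $Q\in O(4)$ map $M_{\mathbf k}$ to $M_{\mathbf k'}$, where both words have length $m$. Then $Q(C_j)$ meets some core $C'_{\pi(j)}$. Otherwise it would lie in one sheet and project injectively into a small disc, which is impossible for a surface of positive genus.

The distance estimates show that $\pi$ is injective and preserves adjacency. So $\pi$ is dihedral.

The set $Q(C_j)$ lies in the part of $M_{\mathbf k'}$ over $D_{\pi(j)}(1/m)$, which has genus $k'_{\pi(j)}$. Hence $k_j\le k'_{\pi(j)}$. The two closed surfaces have the same genus, so equality holds for every $j$. This proves the first assertion.

Now suppose $\mathbf k$ has trivial dihedral stabilizer. Then $\pi$ is the identity for every symmetry $Q$ of $M_{\mathbf k}$. So $Q$ moves every point of the knot $t\mapsto(e^{it},e^{3it})$ by $o(1)$. This knot spans $\mathbb R^4$, so $\|Q-I\|=o(1)$, uniformly over all symmetries. A sufficiently small neighbourhood of $I$ in $O(4)$ contains no nontrivial subgroup. Hence the stabilizer is trivial. ∎

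## 8. The first eigenvalue: proof of Theorem 2(c)

In the sphere of radius $\sqrt2$, the coordinate functions have eigenvalue $1$. Suppose (c) fails along a sequence with $m\to\infty$. Then there are eigenfunctions $f$, orthogonal to the constants and the coordinates, with
$$\int f^2=1,\qquad\int|\nabla f|^2\le1 .$$
The surfaces have bounded mean curvature in $\mathbb R^4$. The Michael–Simon Sobolev inequality [14] and Moser iteration therefore give $\sup|f|\le C$.

Fix a large $R\geq R_0$ and put $\Omega_R=T\setminus\bigcup D_j(R\tau_j)$. Pull $f$ back by $X_{\phi,d}$, and let $f_1,f_2,f_3$ be its restrictions to the sheets over $\Omega_R$.

The metrics of these sheets agree with the flat metric up to a factor $1+O(R^{-2})+o(1)$. Over $\Omega$ the factor is $1+o(1)$. The part of the surface not over $\Omega$ has area $o(1)$. So, for $R$ large enough and in the flat metric,
$$\sum_n\int_\Omega f_n^2=1+o(1),\qquad\sum_n\int_{\Omega_R}|\nabla f_n|^2\le\frac32 .\tag{8.1}$$

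Let $v=\mathbf c\cdot(f_1,f_2,f_3)$, where $\mathbf c$ is one of $\mathbf 1/\sqrt3$, $\mathbf a/\sqrt2$, $\mathbf b/\sqrt6$. We show that, along a subsequence,
$$\int_{\Omega_R}|\nabla v|^2\ge2\int_\Omega v^2-o(1).\tag{8.2}$$
Summing over the three choices of $\mathbf c$ contradicts (8.1).

*The case $\mathbf c=\mathbf 1/\sqrt3$.* Extend $v$ harmonically into the holes. The energy in each hole is at most a constant times the energy in the surrounding annulus of twice the radius. So the extensions are bounded in $H^1(T)$.

A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a function $v_\infty$. The orthogonality conditions on $f$ make $v_\infty$ orthogonal to $1$, $e^{\pm ix_1}$ and $e^{\pm ix_2}$. Hence $\int|\nabla v_\infty|^2\ge2\int v_\infty^2$. The holes have total area $o(1)$, so $1_{\Omega_R}\nabla v$ converges weakly to $\nabla v_\infty$. Lower semicontinuity gives (8.2).

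*The case $\mathbf c\perp\mathbf 1$.* Now $v$ is unchanged when a constant is added to $f$. Apply the trace and Poincaré inequalities on each rescaled connected piece $N_{k_j}\cap\{|x|\le R\}$. With $\vartheta$ the polar angle, they give
$$\sum_j\int_{r_j=R\tau_j}v^2\,d\vartheta\le C_R\int|\nabla f|^2\le C_R .$$

By (3.5), Lemma 3 and Proposition 5(iii), $\Phi>0$ on $\Omega_R$. Put $\hat\Phi=\Phi+\sqrt m$. Expand $\int|\nabla v-v\nabla\log\hat\Phi|^2\ge0$ and integrate by parts. This gives
$$\int_{\Omega_R}|\nabla v|^2\ge\int_{\Omega_R}\frac{2\Phi}{\hat\Phi}v^2-\sum_j\int_{r_j=R\tau_j}\frac{r_j\partial_{r_j}\Phi}{\hat\Phi}\,v^2\,d\vartheta .$$
On the boundary circles $r_j\partial_{r_j}\Phi=1+o(1)$, so the boundary term is $O(C_Rm^{-1/2})$. On $\Omega$ we have $\Phi/\hat\Phi=1-o(1)$, by Proposition 5(iii). This proves (8.2). ∎

## 9. Counting: proof of Theorem 1

Fix $K\ge2$. Call $\sum(k_j+2)$ the *weight* of a word. The generating function for words counted by weight is
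$$\frac1{1-x^3-x^4-\dots-x^{K+2}} .$$
Since $\gcd(3,4)=1$, it has a unique pole of least modulus. This pole is simple and lies at $1/\Theta_K$, where $\Theta_K>1$ solves $\sum_{i=3}^{K+2}\Theta_K^{-i}=1$. So the number of words of weight $g-1$ is asymptotic to a positive multiple of $\Theta_K^g$.

These words have length at least $(g-1)/(K+2)$. For large $g$, Theorem 2 applies to all of them and gives surfaces of genus $g$.

A word fixed by a nontrivial dihedral element is determined by its length, that element, at most two letters, and a subword of weight at most $g/2$. So there are only $O(g^2\Theta_K^{g/2})$ such words. Discard them.

Among the remaining words, keep those of the most frequent length. This loses a factor of at most $g$. Then keep one word from each dihedral orbit, which loses a factor of at most $2g$.

By Theorem 2, we obtain at least $c_K\,g^{-2}\,\Theta_K^g$ pairwise noncongruent closed embedded minimal surfaces of genus $g$. Each has trivial stabilizer, and its first eigenspace is spanned by the coordinates.

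As $K\to\infty$, $\Theta_K$ increases to the solution of $\sum_{i\ge3}x^{-i}=1$, that is, of $x^3=x^2+1$. This proves Theorem 1. ∎
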